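\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cC}{{\mathcal C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Families of isospectral quadratic forms]{Finiteness of the families of isospectral quadratic forms and a uniform bound for theta series}
\author{Claude}
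\date{Autonomous unpublished manuscript}

\begin{abstract}
Two positive definite real quadratic forms of rank $n$ are isospectral if they have the same theta series. We show that, for every $n$, the isospectral pairs lie in finitely many rational linear families of isospectral pairs, up to integral equivalence. In particular, each rank has only finitely many sporadic pairs up to scaling. We also show that two forms are isospectral once their representation numbers agree up to a multiple, depending only on $n$, of the last successive minimum of one of them. Both results hold for Siegel theta series of any degree, and there are analogues for linear relations of bounded length and for compact flat manifolds. Finally, we prove that every maximal family is a symmetric cone. We deduce that if $16\nmid n$, then, with finitely many exceptions up to similarity, a lattice that is not determined by its theta series has a non-scalar symmetric or skew-symmetric endomorphism of bounded norm.
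\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a positive definite real symmetric matrix of size $n$, regarded as the quadratic form $Q[x]=x^tQx$ on $\z^n$. For a real number $t$, let $r(t,Q)$ be the number of $x\in\z^n$ with $Q[x]=t$, and put
$$
\theta_Q(z)=\sum_{t}r(t,Q)e^{\pi i tz}.
$$
Two forms with the same theta series are called {\it isospectral}, because $\theta_Q$ records the Laplace spectrum of the flat torus whose dual lattice has Gram matrix $Q$. It is an old problem to describe all isospectral pairs of a given rank. We refer to \cite{nrr} for a survey.

The problem has been solved only for $n\le3$. Schiemann \cite{s2} proved that isospectral ternary forms are equivalent, and that it is enough to compare the representation numbers up to an explicit multiple of the third successive minimum. In larger rank there are inequivalent isospectral forms. The first example, of rank $16$, is due to Witt \cite{wi} and was applied to tori by Milnor \cite{mi}. Schiemann \cite{s1} found a pair of rank $4$. Conway and Sloane \cite{cs} constructed a family of quaternary pairs depending linearly on four real parameters, and Cervi\~no and Hein \cite{ch} showed that these pairs are inequivalent whenever the parameters are distinct.

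For arbitrary $n$, Wolpert \cite{wo} showed that the forms which are not determined by their theta series lie in a countable union of proper linear subspaces. This leaves open whether new families and new isolated pairs keep appearing in a fixed rank $n\ge4$, or whether a finite classification exists.

A related question is how much of the theta series has to be compared. For integral forms one may use Sturm's bound \cite{st}, but it grows with the level and says nothing about irrational forms. On a compact set of forms, a fixed finite part of the theta series suffices; see \cite{wo}, and \cite{bc} for the analogue for hyperbolic surfaces. As far as we know, no bound of Schiemann's type has been available for any $n\ge4$. The obstacle is the same in both questions. When the successive minima have very different sizes, there are arbitrarily many vectors below the last minimum, and so there are infinitely many ways in which the values of two forms could be matched.

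We use the following notation. Let $\cS$ be the space of real symmetric matrices of size $n$, and let $\cP\subset\cS$ be the cone of positive definite ones. A lattice always means a Euclidean lattice, not necessarily integral, and we identify it with the $GL_n(\z)$-class of its Gram matrix. For a positive integer $g$ and a real symmetric matrix $T$ of size $g$, put
$$
r(T,Q)=\vert\{X\in M_{n,g}(\z):Q[X]=T\}\vert,\qquad Q[X]=X^tQX.
$$
These are the coefficients of the Siegel theta series of degree $g$. We say that $Q$ and $Q'$ are {\it $g$-isospectral} if $r(T,Q)=r(T,Q')$ for all $T$. Taking $T=\diag(t,0,\dots,0)$ shows that such forms are isospectral. We write $\mu(Q)$ for the last successive minimum, that is, the least $t$ such that the vectors $x\in\z^n$ with $Q[x]\le t$ span $\rr^n$.

The purpose of this article is to answer both questions for all $n$ and $g$. In Section 2 we prove a finiteness theorem for theta series with arbitrary weights (Theorem \ref{main}). In Section 3 we deduce that the $g$-isospectral pairs lie in finitely many rational linear families up to equivalence (Theorem \ref{families}). We also find a constant $C=C(n,g)$ such that $Q$ and $Q'$ are $g$-isospectral whenever
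$$
r(T,Q)=r(T,Q')\quad\text{for all $T$ with }\tr T\le C\mu(Q)
$$
(Theorem \ref{bound}), and we prove a similar statement for flat manifolds. In Section 4 we show that every maximal family comes from a formally real Jordan algebra (Theorem \ref{jordan}). If $16\nmid n$, this forces all but finitely many similarity classes of lattices that are not determined by their theta series to have an extra endomorphism of bounded norm. If $n$ is prime, it forces them to have a decomposable sublattice of bounded index (Theorem \ref{endo}).

The proofs use a compactness argument. They give neither numerical values for the constants nor the list of families in any particular rank.

\section{Weighted theta series of reduced forms}

Let $\cM\subset\cP$ be the set of Minkowski reduced forms. We need the following classical facts (see \cite[Chapter 12]{ca}).

\begin{enumerate}
\item[(M1)] Every form in $\cP$ is $GL_n(\z)$-equivalent to a form in $\cM$.
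\item[(M2)] The closure of $\cM$ is a rational polyhedral cone. Thus there are finitely many integral positive semidefinite matrices of which every $Q\in\cM$ is a nonnegative linear combination.
\item[(M3)] There is a constant $c=c(n)$ such that the diagonal entries $a_1\le\dots\le a_n$ of any $Q\in\cM$ satisfy $\mu(Q)\le a_n\le c\mu(Q)$ and
$$
c^{-1}\sum_{l}a_lx_l^2\le Q[x]\le c\sum_l a_lx_l^2\qquad(x\in\rr^n).
$$
\item[(M4)] Only finitely many $\gamma\in GL_n(\z)$ satisfy $Q[\gamma]=Q$ for some $Q\in\cM$.
\end{enumerate}

In this section we fix positive integers $n,g,k$, a finite dimensional complex vector space $W$, and an arbitrary function
$$
w:I\to W,\qquad\text{where } I=\{1,\dots,k\}\times M_{n,g}(\z).
$$
For $i=(l,X)\in I$ and $\omega=(Q_1,\dots,Q_k)\in\cS^k$, put
$$
G_i(\omega)=Q_l[X]\quad\text{and}\quad h_i(\omega)=\tr G_i(\omega).
$$
These are linear functions of $\omega$ with integer coefficients. If $\omega\in\cP^k$, then only finitely many $i$ have $h_i(\omega)$ below a given bound. Hence we may define
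$$
R(T,\omega)=\sum_{G_i(\omega)=T}w(i).
$$
Put $\mu(\omega)=\max_l\mu(Q_l)$. Let $W(\omega)$ be the subspace of $W$ spanned by all $R(T,\omega)$, and let $W_C(\omega)$ be the subspace spanned by those with $\tr T\le C\mu(\omega)$.

Let $U$ be a rational subspace of $\cS^k$, that is, a real subspace defined by linear equations over $\q$. Assume that $U^+=U\cap\cP^k$ is nonempty. We write $i\sim i'$ if $G_i$ and $G_{i'}$ agree on $U$. Evaluating at a point of $U^+$ shows that each equivalence class $[i]$ is finite. Put
$$
\rho_U(i)=\sum_{i'\sim i}w(i'),
$$
and let $W(U)$ be the span of all $\rho_U(i)$. For any $\omega\in U^+$, we have
\begin{equation}\label{special}
R(T,\omega)=\sum_{[i]\,:\,G_i(\omega)=T}\rho_U(i).
\end{equation}
Therefore
\begin{equation}\label{incl}
W_C(\omega)\subset W(\omega)\subset W(U).
\end{equation}
If $\omega$ avoids a certain countable collection of proper subspaces of $U$, then distinct classes take distinct values at $\omega$, and so $W(\omega)=W(U)$.

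\begin{defn}
A sequence $(\omega_\nu)$ in $\cM^k$ is {\it ordered} if, for every rational linear form $f$ on $\cS^k$, the sign of $f(\omega_\nu)$, taken in $\{-1,0,1\}$, is constant for large $\nu$. The {\it hull} of an ordered sequence is the common kernel of the rational linear forms that vanish at $\omega_\nu$ for all large $\nu$.
\end{defn}

There are only countably many rational linear forms, so every sequence in $\cM^k$ has an ordered subsequence by a diagonal argument. Let $U$ be the hull of an ordered sequence. Since $U$ is cut out by finitely many of the forms in the definition, $\omega_\nu\in U^+$ for all large $\nu$. Furthermore, for every rational linear form $f$,
\begin{equation}\label{nonzero}
f|_U\ne0\quad\Longrightarrow\quad f(\omega_\nu)\ne0\ \text{ for all large }\nu.
\end{equation}
When we pass to a subsequence, we keep the original indices.

In \eqref{nonzero}, the meaning of ``large'' depends on $f$. The next lemma allows us to treat infinitely many forms at once. The idea of comparing vectors simultaneously for all reduced forms, and of passing to the minimal ones, is taken from Schiemann's algorithm for ternary forms \cite{s2}.

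\begin{lem}\label{least}
Let $(\omega_\nu)$ be an ordered sequence and let $J$ be a nonempty subset of $I$. Then there are $j\in J$ and $\nu_0$ such that
$$
h_j(\omega_\nu)\le h_i(\omega_\nu)\quad\text{for all $i\in J$ and all $\nu\ge\nu_0$}.
$$
\end{lem}

\begin{proof}
By (M2), there are $k$-tuples $\eta_1,\dots,\eta_d$ of integral positive semidefinite matrices such that every element of $\cM^k$ is a nonnegative combination of them. Put
$$
v(i)=(h_i(\eta_1),\dots,h_i(\eta_d))\in\z_{\ge0}^d.
$$
By Dickson's lemma \cite{di}, a subset of $\z_{\ge0}^d$ has only finitely many minimal elements for the componentwise order. Hence there is a finite set $J_0\subset J$ such that every $i\in J$ satisfies $v(i_0)\le v(i)$ for some $i_0\in J_0$. Then $h_{i_0}\le h_i$ on all of $\cM^k$. Since the sequence is ordered, the relative order of the finitely many numbers $h_{i_0}(\omega_\nu)$, $i_0\in J_0$, is the same for all large $\nu$. Take $j\in J_0$ giving the smallest one.
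\end{proof}

We call such an index $j$ a {\it least element} of $J$.

\begin{prop}\label{leading}
Let $(\omega_\nu)$ be an ordered sequence with hull $U$, and let $W_0$ be a subspace of $W$. Assume that the set $J=\{i\in I:\rho_U(i)\notin W_0\}$ is nonempty, and let $j$ be a least element of $J$. Then for all large $\nu$,
$$
R(G_j(\omega_\nu),\omega_\nu)\equiv\rho_U(j)\pmod{W_0}.
$$
\end{prop}

\begin{proof}
Let $J_1$ be the set of $i\in J$ such that $h_i=h_j$ on $U$, and put $J_2=J-J_1$. The set $J_1$ is finite. By \eqref{nonzero}, for all large $\nu$ we have $G_i(\omega_\nu)\ne G_j(\omega_\nu)$ for every $i\in J_1$ with $i\not\sim j$.

Assume that $J_2$ is nonempty, and let $j_2$ be a least element of $J_2$. The linear form $h_{j_2}-h_j$ does not vanish on $U$, and it is nonnegative at $\omega_\nu$ for large $\nu$. So there is an integer $\nu_1$ such that
$$
h_i(\omega_\nu)\ge h_{j_2}(\omega_\nu)>h_j(\omega_\nu)\quad\text{for all $i\in J_2$ and all $\nu\ge\nu_1$}.
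$$
In particular, $G_i(\omega_\nu)\ne G_j(\omega_\nu)$ for these $i$ and $\nu$.

Now take $\omega=\omega_\nu$ and $T=G_j(\omega_\nu)$ in \eqref{special}, with $\nu$ large. Every class in the sum other than $[j]$ lies outside $J$, and so contributes an element of $W_0$.
\end{proof}

\begin{thm}\label{main}
There are a constant $C$ and finitely many rational subspaces $U_1,\dots,U_s$ of $\cS^k$, depending only on $n,g,k$ and $w$, with the following property. For every $\omega\in\cM^k$, there is an index $t$ such that
$$
\omega\in U_t\quad\text{and}\quad W_C(\omega)=W(\omega)=W(U_t).
$$
\end{thm}

\begin{proof}
Let $V_1,V_2,\dots$ be a list of all rational subspaces that meet $\cP^k$. Suppose that the theorem is false. In view of \eqref{incl}, for each positive integer $\nu$ there is a point $\omega_\nu\in\cM^k$ such that
\begin{equation}\label{bad}
\text{no $t\le\nu$ satisfies both $\omega_\nu\in V_t$ and $W_\nu(\omega_\nu)=W(V_t)$}.
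\end{equation}
Pass to an ordered subsequence, and let $U$ be its hull. Among the subspaces of $W(U)$ that are contained in $W_\nu(\omega_\nu)$ for all large $\nu$, choose one of largest dimension and call it $W_0$.

Assume that $W_0\ne W(U)$. Then Proposition \ref{leading} applies and gives an index $j$ with $\rho_U(j)\notin W_0$. Since $j$ is fixed, (M3) shows that $h_j(\omega_\nu)\le\nu\mu(\omega_\nu)$ for large $\nu$. Hence $W_\nu(\omega_\nu)$ contains $R(G_j(\omega_\nu),\omega_\nu)$, and therefore contains $W_0+\cc\rho_U(j)$, for all large $\nu$. This contradicts the choice of $W_0$.

Thus $W_0=W(U)$. It follows that $\omega_\nu\in U$ and $W_\nu(\omega_\nu)=W(U)$ for all large $\nu$. Since $U$ is one of the $V_t$, this contradicts \eqref{bad}.
\end{proof}

\begin{cor}\label{relations}
There is a constant $C=C(n,g,k)$ with the following property. Let $Q_1,\dots,Q_k\in\cP$ and $c_1,\dots,c_k\in\cc$. If
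\begin{equation}\label{rel}
c_1r(T,Q_1)+\dots+c_kr(T,Q_k)=0
\end{equation}
whenever $\tr T\le C\max_l\mu(Q_l)$, then \eqref{rel} holds for all $T$. Furthermore, only finitely many subspaces of $\cc^k$ occur as the space of linear relations among the degree $g$ theta series of $k$ forms of rank $n$.
\end{cor}

\begin{proof}
By (M1), we may assume that $\omega=(Q_1,\dots,Q_k)\in\cM^k$. Take $W=\cc^k$, and let $w(l,X)$ be the $l$-th standard basis vector. Then $R(T,\omega)=(r(T,Q_l))_l$, and the space of relations is the annihilator of $W(\omega)$. Both assertions follow from Theorem \ref{main}.
\end{proof}

\begin{exam}
Let $L$ be a binary lattice and let $p$ be a prime. A vector of $L-pL$ lies in exactly one of the $p+1$ sublattices $M$ of index $p$. Hence
$$
\theta_L+p\,\theta_{pL}=\sum_{[L:M]=p}\theta_M.
$$
So infinitely many kinds of relations occur already in rank $2$, but their lengths tend to infinity.
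\end{exam}

\section{Isospectral forms and linear families}

We now take $k=2$, $W=\cc$, $w(1,X)=1$ and $w(2,X)=-1$, unless stated otherwise. Then
$$
R(T,(Q,Q'))=r(T,Q)-r(T,Q'),
$$
and a pair $\omega\in\cP^2$ is $g$-isospectral if and only if $W(\omega)=0$.

\begin{defn}
A {\it family} of degree $g$ is a rational subspace $U\subset\cS^2$ such that $U^+$ is nonempty and consists of $g$-isospectral pairs. It is {\it maximal} if no other family of degree $g$ contains it. It is {\it trivial} if it is contained in $\{(Q,Q[\gamma]):Q\in\cS\}$ for some $\gamma\in GL_n(\z)$. A $g$-isospectral pair is {\it sporadic} if it lies in no family of degree $g$ of dimension greater than one.
\end{defn}

By \eqref{incl} and the remark following it, a rational subspace $U$ meeting $\cP^2$ is a family if and only if $W(U)=0$. The group $\Gamma=GL_n(\z)\times GL_n(\z)$ acts on $\cS^2$ and permutes the families.

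\begin{thm}\label{families}
For any $n$ and $g$, there are finitely many families $U_1,\dots,U_s$ of degree $g$ such that the set of $g$-isospectral pairs of reduced forms is
$$
\cM^2\cap(U_1\cup\dots\cup U_s).
$$
Every $g$-isospectral pair lies in a maximal family, and there are only finitely many maximal families modulo $\Gamma$. In particular, there are only finitely many sporadic pairs up to equivalence and simultaneous scaling.
\end{thm}

\begin{proof}
For the first assertion, keep those subspaces $U_t$ in Theorem \ref{main} for which $W(U_t)=0$. By (M1), every $g$-isospectral pair then lies in a $\Gamma$-translate of some $U_t$, and hence in a maximal family.

Let $U$ be a maximal family. The nonempty open subset $U^+$ of $U$ is covered by the countably many translates of the $U_t$. It cannot be covered by countably many proper subspaces of $U$. So $U$ is contained in one of these translates, and is equal to it by maximality. Finally, a sporadic pair spans a maximal family of dimension one.
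\end{proof}

Corollary \ref{relations} gives a bound in terms of $\max(\mu(Q),\mu(Q'))$. We can remove the dependence on $Q'$, and also bound the difference of the representation numbers.

\begin{thm}\label{bound}
There is a constant $C=C(n,g)$ with the following property. If $Q,Q'\in\cP$ are not $g$-isospectral, then there is a matrix $T$ such that
$$
\tr T\le C\mu(Q)\quad\text{and}\quad 0<\vert r(T,Q)-r(T,Q')\vert\le C.
$$
\end{thm}

\begin{proof}
Suppose not. Then for each $\nu$ there is a pair $\omega_\nu=(Q_\nu,Q'_\nu)\in\cM^2$ that is not $g$-isospectral, and for which the conclusion fails with $C=\nu$. Let $a'_{1,\nu}\le\dots\le a'_{n,\nu}$ be the diagonal entries of $Q'_\nu$. After passing to a subsequence, we may assume that $(\omega_\nu)$ is ordered with hull $U$. We may also assume that, for some $m$ with $0\le m\le n$, the ratio $a'_{l,\nu}/\mu(Q_\nu)$ is bounded for $l\le m$ and tends to infinity for $l>m$. By \eqref{special}, the set $J=\{i:\rho_U(i)\ne0\}$ is nonempty.

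Let $I_0$ consist of all indices $(1,X)$, together with those indices $(2,X)$ for which the last $n-m$ rows of $X$ are zero. By (M3), the ratio $h_i(\omega_\nu)/\mu(Q_\nu)$ is bounded for each $i\in I_0$ and tends to infinity for each $i\notin I_0$. Hence $I_0$ is a union of equivalence classes.

We claim that $I_0$ meets $J$. Otherwise, fix $\nu$ with $\omega_\nu\in U$. Summing $\rho_U$ over the classes in $I_0$ with a given value at $\omega_\nu$, we see that $Q_\nu$ has the same representation numbers as the upper left $m\times m$ block of $Q'_\nu$. The numbers of vectors of norm at most $t$ for these two forms grow like $t^{n/2}$ and $t^{m/2}$. Hence $m=n$ and $I_0=I$, which is impossible since $J$ is nonempty.

Let $j$ be a least element of $J$ and put $T_\nu=G_j(\omega_\nu)$. By the claim, $\tr T_\nu/\mu(Q_\nu)$ is bounded. By Proposition \ref{leading} with $W_0=0$,
$$
r(T_\nu,Q_\nu)-r(T_\nu,Q'_\nu)=\rho_U(j)
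$$
for all large $\nu$, and the right hand side is a nonzero integer independent of $\nu$. This contradicts the choice of $\omega_\nu$.
\end{proof}

\begin{rmk}
The bound has the best possible order of magnitude. For $t\ge1$, the forms $Q=\diag(1,\dots,1,t)$ and $Q'=\diag(1,\dots,1,t+1)$ are not isospectral, but $r(T,Q)=r(T,Q')$ whenever $\tr T<t=\mu(Q)$.

The theorem also shows that if two theta series of rank $n$ and degree $g$ are congruent modulo an integer greater than $C(n,g)$, then they are equal, whatever their levels may be.
\end{rmk}

Other choices of $w$ give results for all compact flat manifolds.

\begin{thm}\label{flat}
There is a constant $C=C(n)$ with the following property. Let $M$ and $M'$ be closed connected flat Riemannian $n$-manifolds with no closed geodesic shorter than $\epsilon$. If their Laplace eigenvalues on functions agree, with multiplicities, up to $C\epsilon^{-2}$, then $M$ and $M'$ are isospectral.
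\end{thm}

\begin{proof}
Write $M=\Pi\backslash\rr^n$. By Bieberbach's theorem, the translations in $\Pi$ form a lattice $\Lambda$ of rank $n$, and $F=\Pi/\Lambda$ is finite. For $v$ in the dual lattice $\Lambda^{\#}$, put $e_v(x)=e^{2\pi i v\cdot x}$. An element $\gamma:x\mapsto Bx+b$ of $\Pi$ satisfies $e_v\circ\gamma=e^{2\pi iv\cdot b}e_{B^tv}$. Taking the trace of the projection onto the $F$-invariant functions gives the standard formula (cf. \cite{mr}): the multiplicity of the eigenvalue $4\pi^2t$ on $M$ is
$$
\sum_{v\in\Lambda^{\#},\ v\cdot v=t}w_M(v),\qquad\text{where}\quad
w_M(v)=\frac1{\vert F\vert}\sum_{\gamma\in F,\ B^tv=v}e^{2\pi iv\cdot b}.
$$

Identify $\Lambda^{\#}$ with $\z^n$ by a basis whose Gram matrix $Q$ is reduced. By (M4), there are only finitely many possibilities for the group of matrices by which $F$ acts, faithfully, on $\z^n$. The element $\gamma^{\vert F\vert}$ is the translation by $\sum_{0\le l<\vert F\vert}B^lb\in\Lambda$. Hence $\vert F\vert\,v\cdot b\in\z$ whenever $B^tv=v$. So $v\mapsto e^{2\pi iv\cdot b}$ is a character of order dividing $\vert F\vert$ on the fixed lattice of $B^t$. It follows that $w_M$ belongs to a finite set of functions on $\z^n$ depending only on $n$.

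Every nonzero vector of $\Lambda$ has length at least $\epsilon$. By Mahler's transference theorem \cite[Chapter VIII]{ca2}, the product of the first minimum of a lattice and the last minimum of its dual is bounded in terms of $n$. Hence $\mu(Q)\le c'(n)\epsilon^{-2}$. The same statements hold for $M'$. Now apply Theorem \ref{main} with $g=1$, $k=2$ and $W=\cc$ to each of the finitely many functions given by $w(1,x)=w_M(x)$ and $w(2,x)=-w_{M'}(x)$.
\end{proof}

\section{Maximal families and Jordan algebras}

In this section we describe the families in Theorem \ref{families}. Products and inverses of pairs of matrices are taken componentwise. A real vector space $\cJ$ of matrices that contains $1$ and is closed under squaring is a Jordan algebra. For $\alpha,\beta,\gamma\in\cJ$, it contains $\alpha\beta+\beta\alpha$, $\alpha\beta\alpha$, $\alpha\beta\gamma+\gamma\beta\alpha$ and all real polynomials in $\alpha$. If its elements are self-adjoint for a positive definite form, then it is formally real, and its elements with positive eigenvalues form a symmetric cone \cite[Chapter III]{fk}.

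Jensen \cite{je} showed that Jordan algebras arise when a set of positive definite matrices and the set of their inverses are both linear. His observation is the second step of the following proof.

\begin{thm}\label{jordan}
Let $U$ be a maximal family of degree $g$, and let $\omega_0=(Q_0,Q_0')$ be a rational point of $U^+$. Then $\omega_0^{-1}U$ is a formally real Jordan algebra defined over $\q$, and $\omega_0^{-1}U^+$ is its symmetric cone. Furthermore, both projections $U\to\cS$ are injective.
\end{thm}

\begin{proof}
Isospectral forms have the same determinant, as one sees by counting vectors of norm at most $t$ for $t\to\infty$. For a positive definite matrix $Y$ of size $g$, Poisson summation gives
$$
\sum_{X}e^{-\pi\tr(Q[X]Y)}=(\det Q)^{-g/2}(\det Y)^{-n/2}\sum_Xe^{-\pi\tr(Q^{-1}[X]Y^{-1})},
$$
where $X$ runs over $M_{n,g}(\z)$. The left hand side, as a function of $Y$, determines all $r(T,Q)$. Hence the diffeomorphism $\iota(\omega)=\omega^{-1}$ of $\cP^2$ preserves the set of $g$-isospectral pairs.

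By Theorem \ref{families}, $U^+$ is the union of the countably many closed subsets $U^+\cap\iota^{-1}(U')$, where $U'$ runs over the families. By Baire's theorem, one of them has an interior point in $U^+$. Since $\iota$ is a rational map, $\iota(U^+)\subset U'$ for this family $U'$. In the same way, $\iota((U')^+)\subset U''$ for some family $U''$. Then $U\subset U''$, and so $U=U''$ by maximality. It follows that $\dim U=\dim U'$.

For $H\in U$ and small $t$, the space $U'$ contains
$$
(\omega_0+tH)^{-1}=\omega_0^{-1}-t\,\omega_0^{-1}H\omega_0^{-1}+t^2\,\omega_0^{-1}H\omega_0^{-1}H\omega_0^{-1}-\cdots.
$$
The linear term and the equality of dimensions show that $U'=\omega_0^{-1}U\omega_0^{-1}$. The quadratic term then shows that $H\omega_0^{-1}H\in U$. Thus $\omega_0^{-1}U$ is closed under squaring. It contains $1$, and its elements are self-adjoint for $\omega_0$. Moreover $H\in U^+$ if and only if all eigenvalues of $\omega_0^{-1}H$ are positive. This proves the first assertion.

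If $(0,H')\in U$, then $\det(Q_0'+tH')=\det Q_0$ for all small $t$. So $(Q_0')^{-1}H'$ is nilpotent. Since it is self-adjoint for $Q_0'$, it is zero. The other projection is treated in the same way.
\end{proof}

The next lemma is a consequence of the structure theory of formally real Jordan algebras. We include a direct proof.

\begin{lem}\label{full}
Let $\cJ$ be a Jordan algebra of self-adjoint operators on a Euclidean space of dimension $n$, with $1\in\cJ$ and $\dim\cJ\ge2$. Assume that only scalars commute with $\cJ$ and that $16\nmid n$. Then $\cJ$ contains all self-adjoint operators.
\end{lem}

\begin{proof}
Choose mutually orthogonal nonzero projections $e_1,\dots,e_r\in\cJ$ with sum $1$ and with $r$ as large as possible. The spectral projections of an element of $\cJ$ lie in $\cJ$. Hence $r\ge2$ and $e_i\cJ e_i=\rr e_i$.

For $i\ne j$, put $B_{ij}=e_i\cJ e_j$. If $b\in B_{ij}$, then $b+b^*\in\cJ$. Squaring it gives $bb^*\in\rr e_i$ and $b^*b\in\rr e_j$. So a nonzero $b\in B_{ij}$ is a similarity from the image of $e_j$ onto the image of $e_i$. For distinct $i,j,l$, the Jordan product of $b+b^*$ and $c+c^*$, where $b\in B_{ij}$ and $c\in B_{jl}$, gives
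\begin{equation}\label{peirce}
B_{ij}B_{jl}\subset B_{il}.
\end{equation}
Therefore ``$i=j$ or $B_{ij}\ne0$'' is an equivalence relation. The sum of the $e_i$ over a class commutes with $\cJ$, so there is only one class. Thus all $e_i$ have the same rank $m$, and $n=rm$.

Use isometries in $B_{12},\dots,B_{1r}$ to identify the images of all $e_i$ with $\rr^m$. Then every $B_{ij}$ is a subspace of $M_m(\rr)$ containing $1$. It suffices to show that $m=1$. The associative algebra generated by all $B_{ij}$ is closed under transposition, and only scalars commute with it. By the double commutant theorem, it is $M_m(\rr)$.

Assume that $r\ge3$. By \eqref{peirce}, all $B_{ij}$ are equal to one space $B$, which is closed under multiplication. So $B=M_m(\rr)$. Since the nonzero elements of $B$ are invertible, $m=1$.

Assume that $r=2$. For $b\in B_{12}$, both $bb^t$ and $(1+b)(1+b)^t$ are scalars, and hence so is $b+b^t$. Thus $B_{12}=B_{21}=\rr\oplus B_0$, where $B_0$ consists of skew-symmetric matrices and $b\mapsto b^2$ is a negative definite quadratic form on $B_0$. Hence $M_m(\rr)$ is a quotient of the Clifford algebra of this form. By \cite{abs}, the Clifford algebras of the negative definite forms of dimensions $0,\dots,7$ are
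$$
\rr,\quad\cc,\quad\mathbb H,\quad\mathbb H^2,\quad M_2(\mathbb H),\quad M_4(\cc),\quad M_8(\rr),\quad M_8(\rr)^2,
$$
and raising the dimension by $8$ tensors the algebra with $M_{16}(\rr)$. So $m=1$ or $8\mid m$. The second case is excluded because $n=2m$.
\end{proof}

We call a lattice {\it inaudible} if it is isospectral to a lattice that is not isometric to it. We will use Wolpert's theorem \cite{wo} in the following form: the Gram matrices of inaudible lattices form a subset of $\cP$ of measure zero.

\begin{thm}\label{endo}
Assume that $16\nmid n$. There is a constant $N=N(n)$ such that, apart from finitely many similarity classes, every inaudible lattice $L$ of rank $n$ has the following properties.
\begin{enumerate}
\item There is a non-scalar endomorphism $\phi$ of $L$ of operator norm at most $N$ such that $\phi^*=\phi$ or $\phi^*=-\phi$.
\item If $n$ is prime, then $L$ has a sublattice $L_1\perp L_2$ of index at most $N$, with $L_1$ and $L_2$ nonzero.
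\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{families} with $g=1$, the lattice $L$ has a Gram matrix $Q$ such that $(Q,Q')\in U^+$ for some $Q'$, where $U$ belongs to a fixed finite list of nontrivial maximal families. The families of dimension one account for finitely many similarity classes. So we fix a nontrivial maximal family $U$ with $\dim U\ge2$, and find a constant $N$ for it.

Choose $\omega_0=(Q_0,Q_0')$ as in Theorem \ref{jordan}, and let $\cJ\subset M_n(\rr)$ be the first projection of $\omega_0^{-1}U$. Then $\dim\cJ=\dim U$, and $Q=Q_0\alpha$ for some $\alpha\in\cJ$. Let $\cC$ be the commutant of $\cJ$ in $M_n(\rr)$. It is defined over $\q$ and is stable under taking adjoints for $Q_0$. We write $\cJ_\q$ and $\cC_\q$ for the sets of rational points.

Suppose that $\cC=\rr$. By Lemma \ref{full}, the first projection $U\to\cS$ is an isomorphism. By Wolpert's theorem, almost every point of $U^+$ then lies in one of the countably many subspaces $\{(S,S[\gamma]):S\in\cS\}$, $\gamma\in GL_n(\z)$. Hence $U$ lies in one of them, which is a contradiction.

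So $\cC_\q$ contains a non-scalar matrix. Taking its self-adjoint or skew-adjoint part and clearing denominators, we get a non-scalar $\phi\in\cC\cap M_n(\z)$ with $\phi^tQ_0=\pm Q_0\phi$. Then
$$
\phi^tQ=\pm Q_0\phi\alpha=\pm Q_0\alpha\phi=\pm Q\phi.
$$
Thus $\phi$ is self-adjoint or skew-adjoint for $Q$. Its operator norm for $Q$ is therefore its spectral radius, which does not depend on $Q$. This proves (1).

Now assume that $n$ is prime. If $\q^n$ has a proper nonzero $\cJ_\q$-invariant subspace $V_1$, let $V_2$ be its orthogonal complement for $Q_0$. Then $V_1$ and $V_2$ are orthogonal for every $Q\in Q_0\cJ$, and (2) holds with $L_i=\z^n\cap V_i$.

Suppose that there is no such subspace. By Schur's lemma, $\cC_\q$ is a division algebra. Its dimension is greater than one and divides $n$, so it is a field $F$ of degree $n$. The commutant of $F$ in $M_n(\q)$ is $F$. Hence $\cJ_\q$ is a subfield of $F$ different from $\q$, that is, $\cJ_\q=F$. Choose a rational point $(\xi,\xi')$ of $\omega_0^{-1}U$ with $F=\q[\xi]$. For each polynomial $P$, the pair $(P(\xi),P(\xi'))$ lies in $\omega_0^{-1}U$. Since the projections are injective, $\xi$ and $\xi'$ have the same minimal polynomial.

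We may therefore identify the two copies of $\z^n$ with $\z$-submodules $A$ and $A'$ of $F$, in such a way that $\xi$ and $\xi'$ both act as multiplication by $\xi$. A symmetric bilinear form on $F$ for which all multiplications are self-adjoint has the shape $\Tr(\delta xy)$. Hence there are $\delta,\delta'\in F^\times$ such that the rational points of $U$ are the pairs of forms
$$
\Tr(\beta\delta x^2)\ \text{ on }A,\qquad \Tr(\beta\delta'y^2)\ \text{ on }A'\qquad(\beta\in F).
$$
Since $\rho_U=0$ and the trace form is nondegenerate, we have
$$
\{\delta x^2:x\in A\}=\{\delta'y^2:y\in A'\}.
$$
So $\delta=c^2\delta'$ for some $c\in F^\times$. The equation $\delta x^2=\delta'y^2$ now means $y=\pm cx$, and hence $A'=cA$. Multiplication by $c$ is an isometry for every $\beta$. Thus $U$ is trivial, which is a contradiction. This proves (2).
\end{proof}

\begin{exam}
The two lattices of Conway and Sloane \cite{cs} lie between $12\z^4$ and $\z^4$, and they are isospectral for every diagonal metric on $\rr^4$. They give a family of dimension $4$, in which we may take $\phi$ to be $12$ times a coordinate projection. Theorem \ref{families} shows that all quaternary isospectral pairs are obtained, up to equivalence and scaling, from finitely many linear families and finitely many sporadic pairs. Finding these explicitly remains open.
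\end{exam}

\end{document}
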